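\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\hypersetup{linkcolor=black,citecolor=black}
\numberwithin{equation}{subsection}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RU}{\mathrm{U}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\End}{\mathrm{End}}
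\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{pro}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}

\begin{document}

\title[Relative character formula]{Relative character formula beyond stability: Bessel models for general linear and unitary groups over Archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bessel models, relative characters, Gan-Gross-Prasad conjectures, orbit method, conductor dropping}
\subjclass[2020]{Primary 22E45; Secondary 11F70, 22E30}

\begin{abstract}
Nelson and Venkatesh found the asymptotics of the relative characters of Archimedean Bessel models of corank one under a stability hypothesis, which says that the analytic conductor does not drop. This article proves a formula without that hypothesis, for general linear and unitary groups of every rank. It applies to all tempered representations and all symbols supported where the stabilizer is a torus, and to arbitrary compactly supported symbols when either of the two infinitesimal characters is uniformly regular. The relative character is asymptotic to the integral over a single stable orbit. This orbit is obtained by replacing the small resultants of the infinitesimal characters with the exact analytic conductors $\exp(-\frac{\gamma'}{\gamma}(\frac12))$. As an application, we bound the average of automorphic branching coefficients over a full ball of parameters.
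\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A local Bessel functional enters the theory of automorphic periods in two ways. Its existence decides on which group a period can be nonzero, and its size converts the period into a central $L$-value. Over Archimedean fields the first question, the local Gan-Gross-Prasad conjecture \cite{GGP12}, is settled. Uniqueness is due to B.~Sun and C.-B.~Zhu \cite{SZ12}. The tempered unitary case is due to H.~He, R.~Beuzart-Plessis and H.~Xue \cite{He17,BP20,Xue23}. The multiplicity formula of C.~Chen \cite{Che23} reduces all classical groups to the tempered basic cases, the last of which was proved in \cite{CCZ26}. This article is about the second question. We begin with its setting.

Let $V=W\oplus\BC e$ be a complex vector space of dimension $n+1$. We consider three cases.
\begin{itemize}
\item[(R)] $(G,H)=(\GL_{n+1}(\BR),\GL_n(\BR))$.
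\item[(C)] $(G,H)=(\GL_{n+1}(\BC),\GL_n(\BC))$.
\item[(U)] $(G,H)=(\RU(V),\RU(W))$, for a hermitian form of any signature with $W=e^\perp$.
\end{itemize}
We identify $\Fg\subset\End(V)$ with its dual by $\langle X,\xi\rangle=\tr(X\xi)$ in cases (R), (U), and by $\langle X,\xi\rangle=2\Re\tr(X\xi)$ in case (C). We write $\xi_H$ for the projection of $\xi$ to $\Fh$, and $x\cdot\xi$ for $\Ad(x)\xi$. The characteristic polynomials of $\xi$ and $\xi_H$ define a map
\[
\Pi:\Fg\to\Fc,\qquad \xi\mapsto(P,Q).
\]
Here $\Fc$ is the space of pairs of monic polynomials of degrees $n+1$ and $n$, whose roots are symmetric under $z\mapsto\bar z$ in case (R) and under $z\mapsto-\bar z$ in case (U). A point $p=(P,Q)$, or an element above it, is \textbf{stable} if $P$ and $Q$ are coprime. The fiber over a stable point is empty or an $H$-torsor, and we put
\[
\Orb(p,a)=\int_H a(x\cdot\xi)\,dx,\qquad \xi\in\Pi^{-1}(p),\quad a\in C_c^\infty(\Fg),
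\]
with the value $0$ if the fiber is empty.

Let $\pi$ and $\sigma$ be irreducible tempered representations of $G$ and $H$. The local period of Ichino and Ikeda \cite{II10} is encoded by the \textbf{relative character}
\[
\CH_\sigma(A)=\int_H\tr(\pi(s)A)\,\overline{\Theta_\sigma(s)}\,ds .
\]
Following P.~Nelson and A.~Venkatesh \cite{NV21}, we evaluate it as $h\to0$ on the operators
\[
\Op_h(a)=\int_\Fg\pi(e^{hX})\,\varpi(hX)\,a^\vee(X)\,dX,\qquad a^\vee(X)=\int_\Fg a(\xi)e^{-i\langle X,\xi\rangle}d\xi,
\]
where $\varpi$ is a fixed even cutoff equal to $1$ near $0$. For a compact set $K\subset\Fg$ and $0\leqslant\delta<1/2$, we denote by $S_\delta(K)$ the class of symbols $a$ supported in $K$ with $\partial^\gamma a\ll_\gamma h^{-\delta|\gamma|}$. The representations may vary with $h$. Their infinitesimal characters, divided by $i$, are multisets $\{\lambda\}$ and $\{\mu\}$ of complex numbers, which we call their \textbf{entries}. Let $p_h=p_h(\pi,\sigma)\in\Fc$ be the point with roots $h\lambda$ and $h\mu$.

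The main local theorem of \cite{NV21} gives
\begin{equation}\label{equ: NV}
\CH_\sigma(\Op_h(a))=\iota(\pi,\sigma)\,\Orb(p_h,a)+O(h^{1-2\delta})
\end{equation}
when $p_h$ stays in a compact set of stable points. The factor $\iota(\pi,\sigma)$ is $1$ in cases (R), (C). In case (U) it is $0$ or $1$ according to a sign rule (Definition \ref{def: iota}). Formula \eqref{equ: NV} underlies the mean value theorem of \cite{NV21} and the subconvex bound of \cite{Nel23}.

Stability means that $|\lambda-\mu|\gg h^{-1}$ for all entries, that is, the conductor of $\pi\times\sigma^\vee$ does not drop. It fails in some of the most studied families, such as the one arising from quantum unique ergodicity. The fibers of $\Pi$ then become singular, and the right side of \eqref{equ: NV} can diverge. T.~Hammonds \cite{Ham26} obtained a formula in a non-stable range for $\mathrm{PGL}_2\times\GL_1$ over non-Archimedean fields. He asked how far it generalizes, and in particular whether a single orbit still governs the asymptotics. We know of no earlier asymptotic formula of this kind in higher rank.

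Our aim is to answer this question in every rank. A single orbit does govern the asymptotics, but in general it is not the orbit above $p_h$. To describe it, fix $p^0=(P^0,Q^0)\in\Fc$ and small disjoint discs $D_m$ of equal radius around the distinct roots $m$ of $P^0Q^0$. For entries $\lambda$ of $\pi$ and $\mu$ of $\sigma$, put $z=\lambda-\mu$, $\psi=\Gamma'/\Gamma$, and
\begin{equation}\label{equ: kappa}
\kappa(\lambda,\mu)=
\begin{cases}
2\exp\Re\psi\big(\tfrac12(\tfrac12+\mathsf a+iz)\big)&\text{in case (R), if $\lambda$ and $\mu$ are real},\\
\exp\Re\psi\big(\tfrac12+|\Im z|+i\Re z\big)&\text{otherwise}.
\end{cases}
\end{equation}
In the first line the entries come from two characters of $\BR^\times$, with quotient $\sgn^{\mathsf a}|\cdot|^{iz}$, $\mathsf a\in\{0,1\}$. By Stirling's formula, $\kappa=|z|+O(1)$ and $\kappa\gg1$.

\begin{defin}\label{def: adapted}
A \textbf{resonance} is a common root $m$ of $P^0$ and $Q^0$ which is a simple root of at least one of them. It is \textbf{compact} if we are in case (U) and $m\in i\BR$. For $p=(P,Q)$ near $p^0$, let $R_m(p)$ be the product of the differences between the roots of $P$ in $D_m$ and the roots of $Q$ in $D_m$. A stable point $p^\natural=p_h+O(h)$ is \textbf{adapted} to $(\pi,\sigma)$ if the following hold.
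\begin{enumerate}
\item For every noncompact resonance $m$,
\[
|R_m(p^\natural)|=\prod_{h\lambda,\,h\mu\in D_m}h\,\kappa(\lambda,\mu).
\]
\item For every compact resonance $m$, the ratio $R_m(p^\natural)/R_m(p_h)$ is positive. If $R_m(p_h)=0$, we first perturb the entries as in Definition \ref{def: perturbation}.
\end{enumerate}
\end{defin}

Adapted points exist (Lemma \ref{lem: adapted}). The product in (1) is an analytic conductor. Indeed, let $F_m=\BR$ if $m$ is real in case (R), and $F_m=\BC$ otherwise. The entries in $D_m$ cut out a representation $\rho_m$ of the Weil group of $F_m$ from the tensor product of the $L$-parameters of $\pi$ and $\sigma^\vee$, and \eqref{equ: kappa} says that
\[
\prod_{h\lambda,\,h\mu\in D_m}\Big|\frac{\kappa(\lambda,\mu)}{2\pi}\Big|_{F_m}
=\exp\Big(2\Re\frac{L'}{L}\big(\tfrac12,\rho_m\big)\Big)=\exp\Big(-\frac{\gamma'}{\gamma}\big(\tfrac12,\rho_m\big)\Big).
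\]

Let $\CU\subset\Fg$ be the open set of elements whose stabilizer in $H$ is an algebraic torus, possibly trivial.

\begin{theorem}\label{thm: main}
Let $p^0\in\Fc$, let $0\leqslant\delta<1/2$, and let $K\subset\Fg$ be compact with $K\cap\Pi^{-1}(p^0)\subset\CU$. There are a neighborhood $\CN$ of $p^0$ and a constant $C$ such that, for small $h$,
\[
\CH_\sigma(\Op_h(a))=\iota(\pi,\sigma)\,\Orb(p^\natural,a)+O\big(h^{1-2\delta}\log^C(1/h)\big).
\]
The estimate is uniform in all irreducible tempered $\pi,\sigma$ with $p_h(\pi,\sigma)\in\CN$, all adapted $p^\natural$, and all $a\in S_\delta(K)$.
\end{theorem}

No lower bound on $|\lambda-\mu|$ is assumed, and entries of $\pi$ and $\sigma$ may coincide. In the Gan-Gross-Prasad conjecture the values of $\gamma$-factors at $1/2$ decide whether the functional exists. By Theorem \ref{thm: main}, their logarithmic derivatives at $1/2$ control its size. The next theorem describes the range of the formula.

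\begin{theorem}\label{thm: range}
\begin{enumerate}
\item If $\gcd(P^0,Q^0)$ is squarefree, then Theorem \ref{thm: main} holds for every compact $K$. In particular, this is so when one of $P^0,Q^0$ has distinct roots and the other is arbitrary.
\item If $H$ acts freely at all points of $K$, then $\Orb(\cdot,a)$ extends smoothly to $\Fc$, and \eqref{equ: NV} holds with error $O(h^{1-2\delta}\log^C(1/h))$ for all tempered $\pi,\sigma$ with $p_h$ in any bounded set.
\item In case (R) with $n=2$, let $\pi=|\cdot|^{iT}\times1\times|\cdot|^{-iT}$. For fixed $\sigma$ and fixed $a\in C_c^\infty(\Fg)$,
\[
\CH_\sigma(\Op_{1/T}(a))=c_1(a)\Big(\log\frac{T}{2\pi}-\Re\frac{L'}{L}\big(\tfrac12,\sigma\big)\Big)+c_0(a)+O(T^{-1}\log^CT),
\]
where $c_0(a)$ and $c_1(a)$ do not depend on $\sigma$.
\end{enumerate}
\end{theorem}

The points excluded in \eqref{equ: NV} form a hypersurface, while those excluded in (1) have codimension three. Point (3) is the family attached to quantum unique ergodicity for Maass forms.

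We give one global application. In case (R) or (C), let $\Gamma\subset G$ be a cocompact lattice such that $\Gamma_H=\Gamma\cap H$ is cocompact in $H$. For irreducible tempered $\pi\subset L^2(\Gamma\backslash G)$ and $\sigma\subset L^2(\Gamma_H\backslash H)$, multiplicity one defines the \textbf{branching coefficient} $\CL(\pi,\sigma)\geqslant0$ by
\[
\|\mathrm{pr}_\sigma(v|_{\Gamma_H\backslash H})\|^2=\CL(\pi,\sigma)\,\CH_\sigma(v\otimes\bar v),\qquad v\in\pi\text{ smooth}.
\]
For everywhere tempered Hecke eigenspaces on anisotropic unitary groups, these are normalized central $L$-values \cite{BPCZ22}.

\begin{theorem}\label{thm: average}
Let $d$ be the real dimension of a Borel subgroup of $H$, and let $T\geqslant1$. Uniformly in all tempered $\pi\subset L^2(\Gamma\backslash G)$ with entries $|\lambda|\leqslant T$,
\[
\sum_{\sigma}\CL(\pi,\sigma)\ll_\Gamma T^{d},
\]
where $\sigma$ runs over any orthogonal family of tempered subrepresentations with entries $|\mu|\leqslant T$.
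\end{theorem}

The Plancherel volume of the ball $|\mu|\leqslant T$ has order $T^d$, so this is a bound of Lindel\"of strength on average. No part of the ball is removed.

Two situations are not covered by Theorem \ref{thm: main}. We do not treat orthogonal groups. We also do not treat points outside $\CU$, such as those in the example with two nilpotent cones in \cite{Ham26}. Near such points orbital integrals can grow like a power (Remark \ref{rmk: outside}).

The proof of Theorem \ref{thm: main} has three ingredients. Let $S$ be the stabilizer of a point $\xi_0\in\CU$, and let $a$ be supported near $\xi_0$.
\begin{enumerate}
\item (Localization) The integral over $H$ concentrates near $S$. In the stable case $S$ is trivial. Here it can be noncompact, and all of it contributes.
\item (Passage to the Lie algebra) Kirillov's formula holds far from the identity, and $e^Ye^X$ is conjugate to $e^{Y+X+O(|X|^2)}$ with constants that are only polynomial in $|Y|$. This expresses the relative character as an average of orbital integrals at nearby points.
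\item (Evaluation) These orbital integrals have jumps and logarithmic singularities. The average leaves the value of a step function unchanged, because the jumps are at half-integers. It turns each logarithm into a local term of Weil's explicit formula.
\end{enumerate}

The operators $\Op_h$ and the use of Kirillov's formula on both groups are from \cite{NV21}. Character formulas centered at elliptic elements go back to \cite{DHV84}. The differential equation behind (2) is of the type used in \cite{KV78,AM00}. For $\GL_1$, the appearance of Weil's distribution in a truncated trace is due to A.~Connes \cite{Con99}, and its description as the Fourier transform of a logarithm is emphasized by J.-F.~Burnol \cite{Bur99}. Similar logarithms occur in semiclassical analysis near a hyperbolic point \cite{CP94}.

The plan is as follows. Section \ref{section: prelim} recalls character formulas and describes the geometry near a point of $\CU$. Section \ref{section: integral} carries out (1) and (2). Section \ref{section: proof} carries out (3) and proves Theorem \ref{thm: main}. Section \ref{section: applications} proves Theorems \ref{thm: range} and \ref{thm: average}. The conjugation lemma is in the appendix.

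\section{Preliminaries}\label{section: prelim}

Haar measures on a group and on its Lie algebra are taken to be compatible, and Fourier variables carry the dual measures. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Representations and characters}\label{section: characters}

For $z\in\BC$ with $2\Im z\in\BZ$, let $\chi_z$ be the character $e^y\mapsto e^{2i\Re(yz)}$ of $\BC^\times$. By \cite{KZ82}, an irreducible tempered $\pi$ is parabolically induced from the following data.
\begin{itemize}
\item In case (C), characters $\chi_\lambda$, each with the entry $\lambda$.
\item In case (R), a list of \textbf{blocks}. A block is a character $\sgn^{\mathsf a}|\cdot|^{i\lambda}$, with the real entry $\lambda$, or the discrete series of $\GL_2(\BR)$ attached to $\chi_z$ with $z\notin\BR$, with the entries $z,\bar z$.
\item In case (U), characters $\chi_z$, each with the entries $z,-\bar z$, and a discrete series or limit of discrete series of a smaller unitary group. Its Harish-Chandra parameter, divided by $i$, is an elliptic element. The eigenvalues of this element are the \textbf{discrete} entries. Each has a sign, that of the hermitian form on its eigenline.
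\end{itemize}
The same holds for $\sigma$. Discrete entries lie in $i(\frac n2+\BZ)$ for $\pi$ and in $i(\frac{n-1}2+\BZ)$ for $\sigma$. Hence
\begin{equation}\label{equ: half}
\lambda-\mu\in i(\tfrac12+\BZ)\quad\text{for discrete entries }\lambda,\mu.
\end{equation}

\begin{defin}\label{def: perturbation}
A \textbf{perturbation} of $(\pi,\sigma)$ is a sequence of systems of $2n+1$ distinct entries converging to those of $(\pi,\sigma)$. It is obtained by moving the real parts of the non-discrete entries, and by moving the Harish-Chandra parameters into their open chambers. Each term determines regular semisimple orbits $\CO\subset\Fg$ and $\CO'\subset\Fh$.
\end{defin}

\begin{defin}\label{def: iota}
In cases (R), (C), put $\iota(\pi,\sigma)=1$. In case (U), let $P,Q$ have the perturbed entries as roots, and let $\sgn(e)$ be the sign of the form on $\BC e$. Put $\iota(\pi,\sigma)=1$ if the signs of all discrete entries $\lambda$ and $\mu$ are, respectively,
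\begin{equation}\label{equ: signs}
\sgn(e)\sgn\frac{Q(\lambda)}{P'(\lambda)}\quad\text{and}\quad\sgn(e)\sgn\frac{P(\mu)}{Q'(\mu)},
\end{equation}
and put $\iota(\pi,\sigma)=0$ otherwise.
\end{defin}

A pair of roots $z,-\bar z$ contributes a negative factor on $i\BR$. So the signs \eqref{equ: signs}, and the condition in Definition \ref{def: adapted}(2), depend only on the order of the discrete entries. This is the interlacing form of the Gan-Gross-Prasad recipe (compare \cite{He17,Xue23}), a fact that we do not use.

Write $\xi=\left(\begin{smallmatrix}\xi_H&b\\ c&d\end{smallmatrix}\right)$, and let $e^*$ be the coordinate along $e$. Then
\begin{equation}\label{equ: resolvent}
\frac{Q(z)}{P(z)}=e^*(z-\xi)^{-1}e,\qquad \frac{P(z)}{Q(z)}=z-d-c(z-\xi_H)^{-1}b .
\end{equation}
If $b$ is cyclic for $\xi_H$, then in the basis $b,\xi_Hb,\dots,\xi_H^{n-1}b,e$ the matrix of $\xi$ is determined by $(P,Q)$, and every pair occurs over $\BC$. We call this the \textbf{companion form}. For stable $\xi$ the vector $b$ is cyclic, since otherwise $\xi$ and $\xi_H$ have a common quotient. This gives the torsor property of stable fibers.

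In case (U), $c$ is the pairing with $-b$ divided by the hermitian square of $e$. Taking residues in \eqref{equ: resolvent} shows that \eqref{equ: signs} gives the signs of the eigenlines of $\xi$ and $\xi_H$. A regular semisimple orbit is determined by its eigenvalues and these signs. Therefore, in all cases, if $\Pi(\xi)$ has the perturbed entries as roots, then
\begin{equation}\label{equ: iota}
\xi\in\CO\text{ and }\xi_H\in\CO'\iff\iota(\pi,\sigma)=1 .
\end{equation}

\begin{lem}\label{lem: adapted}
If $p_h$ is close to $p^0$ and $h$ is small, then adapted points exist, with a uniform constant in $p^\natural=p_h+O(h)$.
\end{lem}
\begin{proof}
Start from a stable point within $h$ of $p_h$ given by a perturbation, and factor $P=\prod P_m$, $Q=\prod Q_m$ according to the discs. At a resonance one of $P_m,Q_m$ is linear. Adding a constant to the other changes $R_m$ by that constant, up to sign. Since $\kappa=|\lambda-\mu|+O(1)$, a constant $O(h)$ achieves condition (1). We do this at each noncompact resonance, respecting the symmetry of the roots.
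\end{proof}

We use the following known facts. Let $\beta_\CO$ be the Liouville measure of a regular semisimple orbit, normalized as in Kirillov's formula, and let $\theta_\CO(X)=\int e^{i\langle X,\xi\rangle}d\beta_\CO(\xi)$. We write $D_\Fg,D_H$ for the Weyl discriminants, $j$ for the Jacobian of $\exp$, and $\|s\|=|s|+|s^{-1}|$.
\begin{itemize}
\item[(F1)] The function $|D_\Fg|^{-1/2}$ is locally integrable, and $|\theta_\CO|\ll|D_\Fg|^{-1/2}$ uniformly in $\CO$ (Harish-Chandra; see \cite[Chapter 1]{BP20}). In particular $\beta_\CO(|\xi|\leqslant R)\ll(1+R)^C$. Up to a constant independent of $\CO$, the measure $\beta_\CO$ is the quotient of the Lebesgue measure on $\Fg$ by the Lebesgue measure on characteristic polynomials.
\item[(F2)] Along a perturbation, $\beta_\CO$ converges to a tempered measure $\beta_\pi$. Its Fourier transform $\theta_\pi$ equals $j^{1/2}\cdot\Theta_\pi\circ\exp$ near $0$ \cite{Ros78,Ros80}.
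\item[(F3)] For $f$ supported in a fixed compact set, $|\tr(\pi(s)\pi(f))|\ll\Xi_G(s)\|f\|_{C^{N_0}}$ for some $N_0$, uniformly in tempered $\pi$. This follows from \cite{CHH88} by decomposing into isotypic parts under a maximal compact subgroup. Also $|\Theta_\sigma|\ll|D_H|^{-1/2}$ uniformly in tempered $\sigma$, and
\[
\int_H\Xi_G(s)\|s\|^c|D_H(s)|^{-1/2}ds<\infty
\]
for some $c>0$. Indeed $\Xi_G(s)\ll\Xi_H(s)\|s\|^{-2c}$ by the usual bounds for $\Xi$, and $\Xi_H|D_H|^{-1/2}(1+\log\|s\|)^{-N}$ is integrable for large $N$ \cite{HC66}.
\end{itemize}

We need (F2) on large charts. Fix the $n+1$ angles $\alpha=l\pi/(n+2)$, $1\leqslant l\leqslant n+1$, and put $\vartheta=\pi/(100(n+2))$.

\begin{defin}
The $\alpha$-\textbf{margin} of $s\in G$ is the minimum of $\big||\arg z|-\alpha\big|$ over its eigenvalues $z$, where $|\arg z|\leqslant\pi$. The $\alpha$-\textbf{chart} is the set of $s$ with margin $>\vartheta$. On it we write $s=\eps e^Y$ as follows.
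\begin{enumerate}
\item In cases (C), (U), $\eps=1$ and $Y$ is the logarithm of $s$ with arguments in $(\alpha-2\pi,\alpha)$.
\item In case (R), $\eps$ is $-1$ on the generalized eigenspaces with $|\arg z|>\alpha$ and $+1$ on the others, and $Y$ is the principal logarithm of $\eps s$.
\end{enumerate}
\end{defin}

The element $Y$ lies in the centralizer $\Fg_\eps$, and we write $Y^\pm$ for its components on the eigenspaces of $\eps$. Put
\[
\CD_G(Y)=\Big|\det\Big(\frac{1-e^{-\ad Y}}{\ad Y}\,\Big|\,\Fg_\eps\Big)\det\big(1+e^{-\ad Y}\,\big|\,\Fg_\eps^\perp\big)\Big| .
\]
We define $\CD_H$ in the same way. In the coordinates $s=x\eps e^Yx^{-1}$ on a chart of $H$, with $x\in H/H_\eps$ and $Y\in\Fh_\eps$, the Haar measure is $\CD_H(Y)\,dx\,dY$.

\begin{lem}\label{lem: character}
Almost everywhere on each chart,
\[
\CD_G(Y)^{1/2}\Theta_\pi(\eps e^Y)=\sum\omega_{\pi^-}(-1)\,\theta_{\pi^+}(Y^+)\,\theta_{\pi^-}(Y^-).
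\]
If $\eps=1$, the right side means $\theta_\pi(Y)$. Otherwise the sum is over the splittings of the list of blocks into two lists $\pi^\pm$ whose sizes are the dimensions of the eigenspaces of $\eps$, and $\omega$ is the central character.
\end{lem}
\begin{proof}
Let $Y$ be regular, and suppose that the eigenvalues of $\ad Y$ have imaginary parts in $(-2\pi,2\pi)$. Then $tY$ and $e^{tY}$ are regular for $0<t\leqslant1$. Both sides of (F2) are analytic along this ray, so (F2) holds at $Y$. This proves the case $\eps=1$.

In case (R), the value of $|D_G|^{1/2}\Theta_\pi$ at a regular element is a sum over the invariant decompositions of $\BR^{n+1}$ into subspaces of the sizes of the blocks. Each term is the product of the normalized characters of the blocks. An invariant plane not contained in an eigenspace of $\eps$ carries one positive and one negative eigenvalue, and there the discrete series characters of $\GL_2(\BR)$ vanish. We group the remaining terms by the splitting they define and apply the first paragraph to $\pi^\pm$.
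\end{proof}

\subsection{Stabilizers}

Regard $\End(W)$ as a subalgebra of $\End(V)$, extending by zero on $e$, and let $\CA_\xi\subset\End(W)$ be the commutant of $\xi$. Then $\xi\in\CU$ if and only if $\CA_\xi$ has no nonzero nilpotent element.

\begin{lem}\label{lem: stabilizer}
Let $\Pi(\xi)=(P,Q)$.
\begin{enumerate}
\item If $\xi\in\CU$, then $\CA_\xi$ is spanned by orthogonal idempotents of rank one. The eigenvalues of $\xi$ on their images are distinct resonances of $(P,Q)$.
\item If $\gcd(P,Q)$ is squarefree, then $\xi\in\CU$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The algebra $\CA_\xi$ is a product of copies of $\BC$. If $E$ is a minimal idempotent, the commutant of $\xi$ on $EV$ lies in $E\CA_\xi E=\BC E$, so $EV$ is a line. Two such lines with the same eigenvalue would give a nilpotent element of $\CA_\xi$.

Let $m$ be the eigenvalue on $EV$, and let $\xi''$ be the restriction of $\xi$ to $\ker E$, with invariants $(P'',Q'')$. Then $P=(z-m)P''$ and $Q=(z-m)Q''$. Suppose that $P''(m)=Q''(m)=0$. If $\ker(m-\xi'')$ has dimension at least two, it contains a nonzero vector of $W$. If not, the adjugate of $m-\xi''$ is $f\otimes f^*$, for an eigenvector $f$ and an eigencovector $f^*$, and $0=Q''(m)=e^*(f)f^*(e)$. So there is an eigenvector $f\in W$, or an eigencovector $f^*$ killing $e$. A nonzero map $EV\to\BC f$, or the map $\ker E\to EV$ given by $f^*$, is then a nilpotent element of $\CA_\xi$. This is a contradiction.

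(2) Suppose that $Y\in\CA_\xi$ is nonzero with $Y^2=0$. Then $YV\subset W\cap\ker Y$, and both $V/\ker Y$ and $W/(W\cap\ker Y)$ are isomorphic to $YV$, compatibly with $\xi$ and $\xi_H$. So the square of the characteristic polynomial of $\xi$ on $YV$ divides $P$ and $Q$.
\end{proof}

\subsection{Slices and orbital integrals}\label{section: slice}

From here to the end of Section \ref{section: proof}, fix $\xi_0\in\CU$ above $p^0$. By Lemma \ref{lem: stabilizer}, its stabilizer is $S=\prod_jT_j$. The factors are indexed by certain resonances $m_j$, taken up to the symmetry of the roots, and
\[
(T_j,\ell_j)=\begin{cases}(\BR^\times,2)&\text{if $m_j$ is real in case (R)},\\ (\RU(1),0)&\text{if $m_j$ is compact},\\ (\BC^\times,2\pi)&\text{otherwise}.\end{cases}
\]
This also defines the constants $\ell_j$. The coordinates $t_j$ on $S$, and $y_j$ or $\nu_j$ on its Lie algebra $\Fs=\bigoplus\Fs_j$, are the eigenvalues on the line attached to $m_j$. The measure $dt_j$ is the Lebesgue measure in $\log t_j$. Let $\Fs^\perp$ be the orthogonal complement of $\Fs$ in $\Fh$.

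Choose an $S$-stable complement $M$ of $[\Fh,\xi_0]$ in $\Fg$, which is a complex subspace in case (C). As $S$-modules, $M\cong\Fs\oplus\Fg/\Fh$. Hence $M=M_0\oplus\bigoplus M_j$, where $S$ fixes $M_0$ and acts on $M_j$ through $T_j$ as follows.
\begin{itemize}
\item If $T_j=F^\times$, then $M_j=F^2$ and $t(b_j,c_j)=(tb_j,t^{-1}c_j)$. We put $r_j=b_jc_j$.
\item If $T_j=\RU(1)$, then $M_j=\BC$ with the standard action. We put $r_j=|b_j|^2$.
\end{itemize}
For $v\in\xi_0+M$, let $v_0$ be the component of $v-\xi_0$ in $M_0$, and put $q=(v_0,(r_j))$. For $\nu\in\Fs$, the characteristic polynomials of $v$ and $v_H-\nu$ are $S$-invariant functions of $v$. They therefore define a polynomial map $\Pi(q,\nu)\in\Fc$, in which we also allow negative $r_j$ for compact $T_j$. For $p$ near $p^0$, let $R_j(p,\nu)=\prod(\lambda-\mu-\nu_j)$, the product over the roots $\lambda$ of $P$ and $\mu$ of $Q$ in $D_{m_j}$.

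\begin{lem}\label{lem: etale}
Near $q=0$ and $\nu=0$, the equation $\Pi(q,\nu)=p$ has a unique solution $q(p,\nu)$, which is analytic. Its coordinates satisfy
\[
r_j(p,\nu)=u_j(p,\nu)R_j(p,\nu),
\]
where $u_j$ is analytic and does not vanish.
\end{lem}
\begin{proof}
We work over $\BC$, with $\Fg=\End(V)$ and $\Fh=\End(W)$. Let $\omega_1$ be the contraction of a volume form on $\Fg$ with the $n^2$ vector fields of a basis of $\Fh$. Let $\omega_2$ be the pullback by $\Pi$ of a volume form on $\Fc$. Both are $(2n+1)$-forms with homogeneous coefficients of degree $n^2$. Where the stabilizer is trivial, $\omega_1\neq0$ and $\omega_2$ is a multiple of $\omega_1$.

The stabilizer is trivial unless both $\det(b,\xi_Hb,\dots)$ and $\det(c,c\xi_H,\dots)$ vanish. These polynomials are coprime. Indeed, a common factor would involve $\xi_H$ only, and would vanish only on the matrices without a cyclic vector, which contain no hypersurface. So $\omega_2/\omega_1$ is regular outside codimension two. It is therefore a polynomial of degree zero, and it is nonzero because $\Pi$ is surjective.

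Near $\xi_0$ we have $\Fg=[\Fs^\perp,v]\oplus M$, and contracting $db_j\wedge dc_j$ with $b_j\partial_{b_j}-c_j\partial_{c_j}$ gives $dr_j$. So $\omega_1$ restricts to a unit times $dv_0\wedge\bigwedge dr_j$ on $\xi_0+M$. The same then holds for $\omega_2$, which says that the Jacobian of $\Pi(q,0)$ at $q=0$ is nonzero.

If $b_j=c_j=0$, then $v$ preserves the line attached to $m_j$, and the eigenvalues of $v$ and $v_H-\nu$ on it differ by $\nu_j$. So $r_j$ divides $R_j$. One of the two factors of $(P,Q)$ belonging to $D_{m_j}$ is linear, so $R_j$ has derivative $\pm1$ in the constant term of the other. Hence $R_j/r_j$ is a unit.
\end{proof}

For small $\varrho>0$, the map $(u,v)\mapsto e^u\cdot v$ is a diffeomorphism from
\[
\{u\in\Fs^\perp,\ v\in\xi_0+M:\ |u|<\varrho,\ |v-\xi_0|<\varrho\}
\]
onto a neighborhood $\Omega$ of $\xi_0$.

\begin{lem}\label{lem: proper}
If $s\in H$ takes $e^{u_1}\cdot v_1\in\Omega$ to $e^{u_2}\cdot v_2\in\Omega$, then $e^{-u_2}se^{u_1}\in S$.
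\end{lem}
\begin{proof}
The group $S$ is closed, so we may move the first point slightly and assume that it is stable. By Lemma \ref{lem: etale}, $v_1$ and $v_2$ have the same $q$, and no $r_j$ is zero. So $v_2=t\cdot v_1$ for some $t\in S$. The stabilizer of $v_1$ is trivial, hence $e^{-u_2}se^{u_1}=t$.
\end{proof}

We define measures $\Fm_r$ on $M_j$. If $T_j$ is noncompact and $r\neq0$, put $\Fm_r(f)=\int_{T_j}f(t,r/t)\,dt$. If $T_j$ is compact, put $\Fm_r(f)=\int_{T_j}f(t\sqrt{\max(r,0)})\,dt$. The mass of $\Fm_r$ on a bounded set is $O(1+\ell_j|\log|r||)$. Let $a$ be supported in $\Omega$, let $p$ be stable and near $p^0$, and let $q=q(p,0)$. By Lemma \ref{lem: proper},
\begin{equation}\label{equ: orbital}
\Orb(p,a)=\int_{H/S}\Big(\delta_{v_0}\otimes\bigotimes_j\Fm_{r_j}\Big)\big(v\mapsto a(x\cdot v)\big)\,dx
\end{equation}
if $r_j>0$ for all compact $T_j$, and $\Orb(p,a)=0$ otherwise. In such formulas $x=e^u$, and the integrand is extended by zero outside the range of $(u,v)$ above.

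\begin{lem}\label{lem: log}
For $f$ supported in a fixed compact subset of $M_j$, and small nonzero $r,r'$,
\[
\Fm_r(f)=\Fm_{r'}(f)+\ell_j\log|r'/r|\,f(0)+O\Big(|r-r'|\log\frac1{|r-r'|}\,\|f\|_{C^2}\Big).
\]
\end{lem}
\begin{proof}
If $T_j$ is compact, the constant term of $\nabla f$ contributes nothing to $\partial_r\Fm_r(f)$, so this derivative is $O(\|f\|_{C^2})$.

Let $T_j$ be noncompact, and let $\phi$ be a radial cutoff equal to $1$ near $0$. For $f=\phi(b)\phi(c)$ the formula holds without error. So we may assume that $f(0)=0$. Then $f$ is the sum of $\phi(b)f(0,c)$, which vanishes on $c=0$, and a function vanishing on $b=0$. By symmetry we may assume that $f$ vanishes on $b=0$. Now $f$ and $\partial_cf$ are $O(|b|\,\|f\|_{C^2})$. So $\Fm_r(f)$ is continuous at $r=0$, and its derivative in $r$ is $O(\log(1/|r|)\|f\|_{C^2})$. We integrate along the segment from $r$ to $r'$.
\end{proof}

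\section{The integral method}\label{section: integral}

This section expresses the relative character through the measures $\Fm_r$. Put $\Lambda=\log^2(1/h)$. A quantity is \textbf{negligible} if it is $O(h^N)$ for every $N$. A function is \textbf{moderate} if it and each of its derivatives are $O(\Lambda^C)$, with $C$ depending on the order. We will use the following consequence of Cramer's rule and Cauchy's formula.
\begin{itemize}
\item[(M)] Let $A$ be a matrix of size $O(\Lambda^C)$, and let $f$ be holomorphic and $O(\Lambda^C)$ within a fixed distance of its spectrum. Then $A'\mapsto f(A')$ is holomorphic and moderate on a ball of radius $\Lambda^{-C'}$ around $A$.
\end{itemize}

\subsection{The integral away from the stabilizer}

Choose $\varrho_0$ small compared with $\varrho$, so that $\Omega$ contains the ball of radius $10\varrho_0$ around $\xi_0$. Let $K_0$ be the closed ball of radius $\varrho_0$ around $\xi_0$. Put $F(s)=\tr(\pi(s)\Op_h(a))$.

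\begin{lem}\label{lem: elliptic}
\begin{enumerate}
\item If $a\in S_\delta(K)$ and $p_h$ stays in a compact set disjoint from $\Pi(K)$, then $\CH_\sigma(\Op_h(a))$ is negligible.
\item If $a\in S_\delta(K_0)$ and $s\cdot\Omega\cap\Omega=\emptyset$, then $F(s)\ll_Nh^N\Xi_G(s)$, uniformly in $s$.
\end{enumerate}
\end{lem}
\begin{proof}
Each derivative of $a^\vee$ is $O((1+h^\delta|X|)^{-N})$. Shrinking the support of $\varpi$, even to radius $\Lambda^{-C}$, therefore changes the test function on $G$ negligibly in every $C^N$-norm. By (F3) this is harmless. Here we take a small fixed support.

The test function is a superposition, of total mass $O(h^{-C})$, of the functions $\varpi(X)e^{-i\langle X,\xi\rangle/h}$ with $\xi\in\operatorname{supp}a$. Suppose that a distribution is killed by a polynomial in $h\partial_X$ with bounded smooth coefficients, whose principal symbol at $X=0$ is bounded away from zero on $\operatorname{supp}a$. Then repeated integration by parts shows that its value on these functions is $O(h^N)$ times its norm as a functional on $C^{N_0}$. In both parts (F3) bounds this norm, so it remains to find the operator.

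(1) The distribution $f\mapsto\CH_\sigma(\pi(f))$ is an eigendistribution of the centers of both enveloping algebras. The rescaled central element attached to a coordinate of $\Pi$ has that coordinate as principal symbol, and its eigenvalue is that coordinate of $p_h$, up to $O(h)$. For each $\xi\in K$, some coordinate of $\Pi(\xi)-p_h$ is $\gg1$.

(2) Let $X_2=s\cdot X_1$. The distribution $g\mapsto\Theta_\pi(sg)$ is killed by the difference of the left invariant field $X_2$ and the right invariant field $X_1$. Up to a constant, its symbol at the identity is $\langle X_2-X_1,\xi\rangle$. The graph of $\Ad(s)$ is a linear subspace of $\Fg\times\Fg$ at distance at least $10\varrho_0$ from $(\xi_0,\xi_0)$. So some linear form of norm one vanishes on the graph and is at least $8\varrho_0$ at $(\xi,\xi)$ for all $\xi\in K_0$. Such a form is $(\xi_1,\xi_2)\mapsto\langle X_2,\xi_2\rangle-\langle X_1,\xi_1\rangle$, with $X_2=s\cdot X_1$ and $X_1,X_2$ bounded.
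\end{proof}

\begin{lem}\label{lem: tube}
Let $\varrho$ be small and $s=e^{u_2}te^{-u_1}$, with $t\in S$ and $|u_i|<\varrho$. Then for some $\alpha$ the margin of $s$ is at least $2\vartheta$, and $s=\eps e^Y$ with $|\eps|+|Y|\ll\log\|s\|$.
\end{lem}
\begin{proof}
The $n$ eigenvalues $t_i$ of $t$ on $W$ can be close to at most $n$ of the angles. So we can choose $\alpha$ for which $t$ has margin at least $10\vartheta$. After a bounded conjugation, $s=t(1+E)$ with $|E|\ll\varrho$. The group $S$ is diagonal in a fixed basis. Outside the discs $|z-t_i|<\vartheta|t_i|$ we therefore have $|(z-t)^{-1}t|\ll1$, and
\[
z-s=(z-t)\big(1-(z-t)^{-1}tE\big)
\]
has an inverse on $W$ of size $O(1/|z|)$. So the spectrum of $s$ on $W$ lies in these discs. Cauchy's formula on the boundary of their union bounds $\eps$ and $Y$.
\end{proof}

On the $\alpha$-chart of $H$, the matrix $Z_\alpha(s)=Y+\frac{\pi i}2(1-\eps)$ is a holomorphic branch of $\log s$. Let $H_\alpha$ be the compact set where the margin is at least $2\vartheta$ and $|Z_\alpha|\leqslant\Lambda$. Choose a moderate cutoff on $\End(W)$, with values in $[0,1]$, equal to $1$ on $Z_\alpha(H_\alpha)$ and supported within $\Lambda^{-C}$ of it. Let $\tilde\varphi_\alpha$ be its pullback by $Z_\alpha$, and put
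\[
\varphi_\alpha=\tilde\varphi_\alpha\prod_{\alpha'<\alpha}(1-\tilde\varphi_{\alpha'}).
\]
On the support of $\varphi_\alpha$ the margin is at least $3\vartheta/2$, and $|\eps|+|Y|\ll\Lambda$. By (M), applied to the changes of branch, $\varphi_\alpha$ is a moderate function of $Y$. By Lemma \ref{lem: tube},
\begin{equation}\label{equ: partition}
\sum_\alpha\varphi_\alpha(e^{u_2}te^{-u_1})=1\quad\text{if }\log\|t\|\leqslant c\Lambda .
\end{equation}

From now on $a\in S_\delta(K_0)$. By (F3), the elements with $\log\|s\|\gg\Lambda$ contribute $O(h^{-C}e^{-c\Lambda})$ to the relative character, which is negligible. Together with Lemmas \ref{lem: proper} and \ref{lem: elliptic}(2), this gives
\begin{equation}\label{equ: localized}
\CH_\sigma(\Op_h(a))=\sum_\alpha\int_H\varphi_\alpha(s)F(s)\overline{\Theta_\sigma(s)}\,ds+O(h).
\end{equation}

\subsection{Reduction to the Lie algebra}

Let $\theta_{\pi,\eps}$ be the right side of Lemma \ref{lem: character}. It is the Fourier transform of a signed measure $\beta_{\pi,\eps}$ on $\Fg_\eps$.

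\begin{pro}\label{pro: expansion}
For $s=\eps e^Y$ in the support of $\varphi_\alpha$, and $N$ large in terms of $\delta$,
\[
F(s)=\CD_G(Y)^{-1/2}\Big(\sum_{k<N}h^k\int_{\Fg_\eps}e^{i\langle Y,\xi\rangle}a_k(Y,h\xi)\,d\beta_{\pi,\eps}(\xi)+O(h^2)\Big)+O(h\,\Xi_G(s)).
\]
Here $a_0=a$, and $a_k$ is obtained from $a$ by a differential operator in $\xi$ of order at most $2k$, with coefficients polynomial in $\xi$ and moderate in $Y$.
\end{pro}
\begin{proof}
Shrinking the support of $\varpi$ to radius $\Lambda^{-C}$ gives the last error term. By Lemma \ref{lem: conjugation}, $se^X$ is then conjugate to $\eps e^{U(Y,X)}$. Let $X^\perp$ be the component of $X$ in $\Fg_\eps^\perp$. The map $X\mapsto U(Y,X)-Y+X^\perp$ is the identity up to $O(\Lambda^C|X|^2)$. So it has a moderate inverse $Z\mapsto X(Y,Z)$ on a ball of radius $\Lambda^{-C}$. We change variables, rescale by $h$, and apply Lemma \ref{lem: character}:
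\[
F(s)=\CD_G(Y)^{-1/2}\int_\Fg\theta_{\pi,\eps}(Y+hZ_\eps)\,g(Y,hZ)\,a^\vee\big(X(Y,hZ)/h\big)\,dZ .
\]
Here $Z_\eps$ is the component in $\Fg_\eps$. The function $g$ is the product of the cutoff, the Jacobian, and $(\CD_G(Y)/\CD_G(Y+hZ_\eps))^{1/2}$. It is moderate by (M), and $g(Y,0)=1$.

We expand the last two factors in powers of the explicit $h$. We have
\[
X(Y,hZ)/h=Z+hX_2(Z)+h^2X_3(Z)+\cdots,
\]
with $X_l$ homogeneous of degree $l$. So the coefficient of $h^k$ is a sum of derivatives of $a^\vee$ times polynomials in $Z$ of degree at most $2k$. This is $a_k(Y,\cdot)^\vee$ for a symbol $a_k$ as stated, and Fourier inversion gives the $k$-th term.

The remainder is $O\big(h^{N(1-2\delta)}\Lambda^{C}(1+h^\delta|Z|)^{-N'}\big)$ for every $N'$. By (F1), its integral against $\theta_{\pi,\eps}(Y+hZ_\eps)$ is $O(h^{N(1-2\delta)-\dim\Fg}\Lambda^C)$, which is $O(h^2)$ for large $N$.
\end{proof}

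Put $w=(\CD_H/\CD_G)^{1/2}$. Since $\End(V)/\End(W)=W\oplus W^*\oplus\BC$, the function $w(Y)$ is the product of $|(y/2)/\sinh(y/2)|$ over the eigenvalues $y$ of $Y^+$ and of $|2\cosh(y/2)|^{-1}$ over those of $Y^-$, squared in case (C). It is bounded, and it is moderate by (M).

We insert Proposition \ref{pro: expansion}, and Lemma \ref{lem: character} for $\sigma$, into \eqref{equ: localized}. By (F1) and (F3) the error terms contribute $O(h)$. The main terms vanish unless $\eps$ fixes a point of $K_0$. By Lemma \ref{lem: proper}, such an $\eps$ is $x\eps_Jx^{-1}$ with $|x-1|\ll\varrho_0$. Here $J$ is a set of indices, empty in cases (C), (U), and $\eps_J\in S$ has $t_j=-1$ for $j\in J$ and $t_j=1$ otherwise. We obtain
\begin{equation}\label{equ: Lie}
\CH_\sigma(\Op_h(a))=\sum_{\alpha,J}\int_{H/H_{\eps_J}}\sum_{\pi^\pm,\sigma^\pm}\omega_{\pi^-}(-1)\omega_{\sigma^-}(-1)\sum_{k<N}h^k\,\CI(B_k)\,dx+O(h),
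\end{equation}
where, with $\eps=\eps_J$,
\[
\CI(B)=\iint\widehat B(\xi_H-\eta,h\xi)\,d\beta(\xi)\,d\beta'(\eta),\qquad\widehat B(\zeta,\xi)=\int_{\Fh_\eps}B(Y,\xi)e^{i\langle Y,\zeta\rangle}dY .
\]
The measures are $\beta=\beta_{\pi^+}\otimes\beta_{\pi^-}$ and $\beta'=\beta_{\sigma^+}\otimes\beta_{\sigma^-}$. The leading amplitude is
\[
B_0(Y,\xi)=\varphi_\alpha(x\eps e^Yx^{-1})\,w(Y)\,a(x\cdot\xi),
\]
for $Y$ in the range of the $\alpha$-chart, and zero outside it. The amplitude $B_k$ is formed from $a_k$ in the same way. Each $B_k$ is supported in $|Y|\ll\Lambda$, $|\xi-\xi_0|\ll\varrho_0$, and satisfies
\begin{equation}\label{equ: size}
\partial_Y^\gamma\partial_\xi^{\gamma'}B\ll\mathsf b\,\Lambda^Ch^{-\delta|\gamma'|}
\end{equation}
with $\mathsf b=h^{-2k\delta}$.

\subsection{The integral over the Lie algebra}\label{section: Lie}

By (F2), $\CI(B)$ is the limit of the same expression along a perturbation. In this subsection we work with one term of a perturbation, and all estimates are uniform in that term. So $\beta,\beta'$ are the measures of regular semisimple orbits $\CO\subset\Fg_\eps$ and $\CO'\subset\Fh_\eps$. Let $p\in\Fc$ be the point whose roots are $h$ times the perturbed entries. We assume that $p$ is close to $p^0$.

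For $j\in J$, the element $\xi_0^-$ has exactly one eigenvalue in $D_{m_j}$. If $h\CO^-$ does not have the same property, then $h\CO$ misses the support of $B$. If $h\CO'^-$ does not, then $|\xi_H-\eta|\gg h^{-1}$ on that support, and $\CI(B)$ is negligible by (F1). So we may assume that the splittings select, for each $j\in J$, exactly one entry $\lambda_j$ of $\pi$ and one entry $\mu_j$ of $\sigma$ in $h^{-1}D_{m_j}$. Below we set
\[
\nu_j=\lambda_j-\mu_j\quad(j\in J),
\]
and $d\nu$ means integration over the other coordinates of $\nu\in\Fs$, in the box $|\nu_j|\leqslant h^{-1/2}$. Then $q(p,h\nu)$ has $r_j=0$ for $j\in J$. We define a measure on $\xi_0+M$ by
\[
\Fm^J_\nu=\delta_{v_0}\otimes\bigotimes_{j\in J}\delta_0\otimes\bigotimes_{j\notin J}\Fm_{r_j},\qquad (v_0,(r_j))=q(p,h\nu).
\]
Put $\one(\nu)=1$ if $r_j>0$ for all compact $T_j$, and the points $v$ in the support of $\Fm_\nu^J$ satisfy $v\in h\CO$ and $v_H-h\nu\in h\CO'$. Put $\one(\nu)=0$ otherwise. In cases (R), (C) we always have $\one(\nu)=1$.

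\begin{pro}\label{pro: Lie}
Let $B$ be supported as above and satisfy \eqref{equ: size}. Then $\CI(B)\ll\mathsf b\Lambda^C$, and
\[
\CI(B)=\int_{H_\eps/S}\int\one(\nu)\int_\Fs e^{i\langle y,\nu\rangle}\,\Fm_\nu^J\big(v\mapsto B(x\cdot y,x\cdot v)\big)\,dy\,d\nu\,dx+O(\mathsf b\,h^{1-\delta}\Lambda^C).
\]
\end{pro}
\begin{proof}
\emph{Coordinates.} We first work with the rescaled orbits $h\CO,h\CO'$. Consider the map
\[
(u,X,v,\nu)\mapsto(\xi,\eta)=\big(e^ue^X\cdot v,\ e^u\cdot(v_H-\nu)\big)\in\Fg_\eps\times\Fh_\eps,
\]
where $u\in\Fs^\perp\cap\Fh_\eps$, $X\in M^\perp\cap\Fg_\eps$, $v\in\xi_0+M\cap\Fg_\eps$ and $\nu\in\Fs$. For $y\in\Fs$ we have $[y,v]\in M$, so $\zeta=[X,v]_H$ lies in $\Fs^\perp$. The space $M^\perp$ is dual to $[\Fh,\xi_0]\cong\Fh/\Fs$. Hence $X\mapsto\zeta$ is an isomorphism onto $\Fs^\perp\cap\Fh_\eps$ for $v$ near $\xi_0$. We have
\begin{equation}\label{equ: moment}
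\xi_H-\eta=e^u\cdot\big(\zeta+\nu+O(|\zeta|^2)\big),\qquad\xi=e^u\cdot v+O(|\zeta|).
\end{equation}
So $(x,\zeta,v,\nu)$, with $x=e^u\in H_\eps/S$, are coordinates near $(\xi_0,\xi_{0,H})$. Outside this neighborhood $|\xi_H-\eta|\gg1$ on the support of $B$, and by (F1) that region contributes negligibly.

\emph{The measure.} Let $p_\eps$ be the tuple of characteristic polynomials of $\xi^\pm$ and $\eta^\pm$. It is a function of $(v_0,(r_j)_{j\notin J},\nu)$ only. It determines $\Pi(q,\nu)$ and $(\nu_j)_{j\in J}$ analytically. By Lemma \ref{lem: etale} and a count of dimensions, $(p_\eps,(\nu_j)_{j\notin J})$ are coordinates on the space of $(v_0,(r_j)_{j\notin J},\nu)$. The Lebesgue measure on $M_j$ is a constant multiple of $dr_j\,dt_j$. Dividing $d\xi\,d\eta$ by $dp_\eps$, we find from (F1) that on $h\CO\times h\CO'$
\begin{equation}\label{equ: measure}
d\beta_{h\CO}\,d\beta_{h\CO'}=\CJ(x,\zeta,v,\nu)\,dx\,d\zeta\prod_{j\notin J}d\nu_j\,dt_j .
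\end{equation}
Here $d\zeta$ is dual to $dx$. The function $\CJ$ is smooth on the whole coordinate neighborhood and does not depend on the orbits. The locus where $r_j=0$ for some $j\notin J$ has measure zero in $h\CO\times h\CO'$.

We claim that $\CJ=1$ when $\zeta=\nu=0$. Take $v$ generic, so that the orbits through $\xi$ and $\eta$ are regular semisimple. Their product has dimension $2(\dim\Fh_\eps-\dim\Fs_J)$, where $\Fs_J=\bigoplus_{j\in J}\Fs_j$. The $H_\eps$-orbit of $(\xi,\eta)$ has half this dimension and lies in the zero level of the moment map $\xi_H-\eta$. So it is Lagrangian, and the differential of the moment map identifies its normal space with the dual of its tangent space. At this point the Liouville measure is therefore the product of $dx\prod dt_j$ and the dual measure. By \eqref{equ: moment}, the latter is $d\zeta\prod d\nu_j$. This proves the claim for generic $v$, hence for all $v$. Thus $\CJ=1+O(|\zeta|+|\nu|)$.

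\emph{Rescaling.} Replace $(\zeta,\nu)$ by $(h\zeta,h\nu)$. The resulting power of $h$ in \eqref{equ: measure} is exactly the ratio of $\beta_{h\CO}\otimes\beta_{h\CO'}$ to $\beta\otimes\beta'$. By \eqref{equ: moment} and \eqref{equ: size}, the integrand of $\CI(B)$ times $\CJ$ becomes
\[
\widehat B\big(x\cdot(\zeta+\nu),x\cdot v\big)+O\big(\mathsf b\,h^{1-\delta}\Lambda^C(1+|\zeta|+|\nu|)^{-N}\big).
\]
The range of the $t_j$ has volume $\ll\prod_{j\notin J}(1+\ell_j|\log|r_j||)$. By Lemma \ref{lem: etale}, $|r_j|\asymp\prod h|\lambda-\mu-\nu_j|$. So this volume has integral $O(\Lambda^C)$ against $(1+|\nu|)^{-N}d\nu$, wherever the entries lie. This bounds both the error term and the main term. It also lets us extend the integral over $\zeta$ to the whole space and restrict $\nu$ to the box. Finally,
\[
\int\widehat B\big(x\cdot(\zeta+\nu),\xi\big)\,d\zeta=\int_\Fs B(x\cdot y,\xi)\,e^{i\langle y,\nu\rangle}dy. \qedhere
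\]
\end{proof}

\section{Proof for Theorem \ref{thm: main}}\label{section: proof}

\subsection{Distributions on the stabilizer}

Let $d_j=\dim T_j$, and put
\[
w_j(y)=\Big|\frac{y/2}{\sinh(y/2)}\Big|^{d_j},\qquad\Delta_j(t)=\Big(\frac{|1-t|}{|t|^{1/2}}\Big)^{d_j}.
\]
For $\eps=\eps_J$ and $y\in\Fs$ we have
\begin{equation}\label{equ: w}
w(y)=\prod_{j\notin J}w_j(y_j)\prod_{j\in J}\Delta_j(-e^{y_j})^{-1}.
\end{equation}
For a tempered function $f$ on $\Fs_j$, let $\check f(y)=\int f(\nu)e^{i\langle y,\nu\rangle}d\nu$.

\begin{defin}
A distribution $\CT$ on $T_j$ \textbf{represents} $f$ if its pullback by $\exp$ equals $w_j\check f$ on the region $|\Im y|<2\pi$. Its \textbf{mass} is its value on the constant function $1$.
\end{defin}

For example, the Dirac measure $\delta_1$ represents the constant $1$. For noncompact $T_j$, put
\[
g_j(\nu)=\ell_j\sum_{h\lambda,\,h\mu\in D_{m_j}}\log\frac{\kappa(\lambda,\mu)}{|\lambda-\mu-\nu|}.
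\]
For a pair in this sum, let $z=\lambda-\mu$, and define a function on $T_j$ by
\[
\chi_{\lambda,\mu}(t)=\begin{cases}\chi_z(t)&\text{if }T_j=\BC^\times,\\ \sgn(t)^{\mathsf a}|t|^{iz}&\text{if $T_j=\BR^\times$ and $\lambda,\mu$ are real},\\ \one_{t>0}\;t^{i\Re z}e^{-|\Im z||\log t|}&\text{otherwise}.\end{cases}
\]

\begin{lem}\label{lem: Weil}
\begin{enumerate}
\item Let $T_j$ be compact, and let $f$ be the indicator function of a half-line with endpoint in $i(\frac12+\BZ)$. Then $f$ is represented by a distribution of mass $f(0)$.
\item Let $T_j$ be noncompact. Then $g_j$ is represented by a distribution $\CW_j$ of mass $0$, which equals $\Delta_j(t)^{-1}\sum\chi_{\lambda,\mu}(t)$ on $t\neq1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $y=i\theta$ and $\nu=-ik$. Subtracting $f$ from $1$ if necessary, we may assume that $f=\one_{k>k_0}$ with $k_0\in\frac12+\BZ$. For $|\theta|<2\pi$,
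\[
w_j\check f=\frac1{2\pi}\,\frac{ie^{ik_0\theta}}{2\sin((\theta+i0)/2)}=\frac1{2\pi}\sum_{k\in\BZ,\ k>k_0}e^{ik\theta}.
\]
This is periodic, and its mass is $f(0)$.

(2) We treat one term $f(\nu)=\ell_j\log(\kappa/|z-\nu|)$. The classical formulas for the Fourier transform of the logarithm give, for $y\neq0$,
\[
\check f(y)=\frac{e^{iy\Re z-|\Im z||y|}}{|y|}\ \text{ on }\BR,\qquad\check f(y)=\frac{e^{2i\Re(yz)}}{|y|^2}\ \text{ on }\BC .
\]
At $0$, the distribution $\check f$ is a finite part of this function plus a multiple of the Dirac measure. So $w_j\check f$ agrees with $\chi_{\lambda,\mu}/\Delta_j$ away from $y=0$, and the two glue to a distribution $\CW$ on $T_j$. It decays exponentially in $|\log|t||$. Its mass is continuous in $\Re z$, so we may assume that $z\neq0$.

Let $\phi$ be a cutoff on $\BR$ equal to $1$ near $0$. We test $\CW$ on $\phi(\tau\log|t|)$ and $\check f$ on $\phi(\tau\Re y)$, and let $\tau\to0$. The second pairing tends to $f(0)=\ell_j\log(\kappa/|z|)$. Since $(w_j-1)\check f$ is bounded near $0$, the difference of the two pairings is an absolutely convergent integral. For $T_j=\BR^\times$, the part with $t>0$ tends to
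\begin{equation}\label{equ: Gauss}
\int_\BR e^{iy\Re z-|\Im z||y|}\Big(\frac1{2\sinh|y/2|}-\frac1{|y|}\Big)dy=2\log|z|-2\Re\psi\big(\tfrac12+|\Im z|+i\Re z\big),
\end{equation}
by Gauss's integral for $\psi$. For $T_j=\BC^\times$, write $y=u+i\theta$ and $k=2\Im z$. We have
\[
\int_0^{2\pi}\frac{e^{-ik\theta}\,d\theta}{2\cosh u-2\cos\theta}=\frac{\pi e^{-|ku|}}{\sinh|u|},\qquad\int_\BR\frac{e^{-ik\theta}\,d\theta}{u^2+\theta^2}=\frac{\pi e^{-|ku|}}{|u|},
\]
so the difference tends to $\pi$ times \eqref{equ: Gauss}. In both cases, the identity component of $T_j$ has mass
\[
\ell_j\Big(\log\kappa-\Re\psi\big(\tfrac12+|\Im z|+i\Re z\big)\Big).
\]
This is zero in the second case of \eqref{equ: kappa}, where $\CW$ is supported on the identity component. In the first case, the part with $t<0$ adds $(-1)^{\mathsf a}\pi/\cosh\pi z$. The duplication and reflection formulas give
\[
\log\kappa=\Re\psi(\tfrac12+iz)-\frac{(-1)^{\mathsf a}\pi}{2\cosh\pi z},
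\]
so the mass is again zero.
\end{proof}

\subsection{The sum over the charts}

\begin{proof}[Proof for Theorem \ref{thm: main}]
Cover $K\cap\Pi^{-1}(p^0)$ by the interiors of finitely many balls $K_0$, and take a partition of unity. If $\CN$ is small, the part of $a$ supported away from the fiber has zero orbital integral, and it is negligible by Lemma \ref{lem: elliptic}(1). So we may assume that $a\in S_\delta(K_0)$.

\emph{Step 1: the leading term.} By Proposition \ref{pro: Lie}, the terms with $k\geqslant1$ in \eqref{equ: Lie} are $O(h^{1-2\delta}\Lambda^C)$. In the term with $k=0$, we combine the integrals over $H/H_\eps$ and $H_\eps/S$. Up to an admissible error, the contribution of $\alpha$, $J$ and a pair of splittings is its sign times
\begin{equation}\label{equ: leading}
\int_{H/S}\int\one(\nu)\,\Fm_\nu^J\big(v\mapsto a(x\cdot v)\big)\,\Phi_x(\nu)\,d\nu\,dx,
\end{equation}
where
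\[
\Phi_x(\nu)=\int_\Fs\varphi_\alpha(x\eps_Je^yx^{-1})\,w(y)\,e^{i\langle y,\nu\rangle}dy\ll\Lambda^C(1+|\nu|)^{-N},
\]
and $y$ runs over the range of the $\alpha$-chart. For now the entries are perturbed, as in Section \ref{section: Lie}, and $p=p_h+O(h)$.

\emph{Step 2: comparison with the adapted point.} Let $q^\natural=q(p^\natural,0)=(v_0^\natural,(r_j^\natural))$, and put $\Fm_j^\natural=\Fm_{r_j^\natural}$. Then $q(p,h\nu)=q^\natural+O(h(1+|\nu|))$. For noncompact $T_j$ with $j\notin J$, Lemma \ref{lem: etale} and Definition \ref{def: adapted}(1) give
\[
\ell_j\log\big|r_j^\natural/r_j(p,h\nu)\big|=g_j(\nu_j)+O(h(1+|\nu|)),
\]
where the denominators in $g_j$ are formed with the perturbed entries. Put $g_j=0$ for compact $T_j$. We apply Lemma \ref{lem: log} to one factor at a time, and replace $\Fm^J_\nu$ by
\begin{equation}\label{equ: frozen}
\delta_{v_0^\natural}\otimes\bigotimes_{j\in J}\delta_0\otimes\bigotimes_{j\notin J}\big(\Fm_j^\natural+g_j(\nu_j)\delta_0\big).
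\end{equation}
On a bounded set, the factor of index $j\notin J$ has total variation $O(\Lambda+|g_j(\nu_j)|)$ before and after the replacement. The integral of $|g_j(\nu_j)|(1+|\nu_j|)^{-N}$ is $O(\Lambda)$. So \eqref{equ: leading} changes by $O(h\Lambda^C\|a\|_{C^2})=O(h^{1-2\delta}\Lambda^C)$.

\emph{Step 3: the function $\one$ in case (U).} Let $T_j$ be compact. One of $\pi,\sigma$ has a single entry in $h^{-1}D_{m_j}$, and by symmetry this entry is discrete. The perturbed non-discrete entries are not in $i\BR$. By Lemma \ref{lem: etale}, $r_j(p,h\nu)$ therefore vanishes only on the hyperplanes $\nu_j=\lambda-\mu$ with $\lambda,\mu$ discrete.

Consider a cell cut out by these hyperplanes, on which $r_j>0$ for all compact $T_j$. Taking $b_j=|r_j|^{1/2}$ for all $j$, and $c_j=r_j/b_j$ (or $0$ if $r_j=0$) for noncompact $T_j$, gives a point $v(\nu)$ that depends continuously on $\nu$. A regular semisimple orbit is open and closed among the elements with its characteristic polynomial. Hence $\one$ is constant on the cell. It vanishes on the other cells. So $\one$ depends only on the compact coordinates, and it is a linear combination, with bounded coefficients, of products of constants and indicator functions of half-lines. By \eqref{equ: iota} and Definition \ref{def: adapted}(2),
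\begin{equation}\label{equ: one}
\one(0)=\begin{cases}\iota(\pi,\sigma)&\text{if $r_j^\natural>0$ for all compact $T_j$},\\0&\text{otherwise}.\end{cases}
\end{equation}
This also holds, trivially, in cases (R), (C).

Now let the perturbation converge, with $h$ fixed. We pass to a subsequence along which $\one$ takes the same values on corresponding cells. The functions $\one$ and $g_j$ converge in $L^1$ with the weight $(1+|\nu|)^{-N}$. So the result of Step 2 holds with the true entries. By \eqref{equ: half}, the endpoints of the half-lines now lie in $i(\frac12+\BZ)$, and \eqref{equ: one} is unchanged. By Lemma \ref{lem: Weil}(1), applied in each variable, $\one$ is represented by a distribution $\CT_c$ of mass $\one(0)$ on the product of the compact $T_j$.

\emph{Step 4: gluing.} For $x\in H/S$, apply
\[
\CT_c\otimes\delta_{v_0^\natural}\otimes\bigotimes_{T_j\text{ compact}}\Fm_j^\natural\otimes\bigotimes_{T_j\text{ noncompact}}\big(\delta_1\otimes\Fm_j^\natural+\CW_j\otimes\delta_0\big)
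\]
to the function $v\mapsto a(x\cdot v)$, in the variables of $M$. The result is a distribution $\CT_x$ on $S$. We claim that the total contribution of $\alpha$ and $J$ is
\begin{equation}\label{equ: chart}
\int_{H/S}\CT_x\big(t\mapsto\varphi_\alpha(xtx^{-1})\,\one_{\eps(t)=\eps_J}\big)\,dx+O(h^{1-2\delta}\Lambda^C),
\end{equation}
where $\eps(t)$ is the involution of $t$ in the $\alpha$-chart.

To see this, extend the integral over $\nu$ from the box to the whole space, and use \eqref{equ: w} and \eqref{equ: frozen}. For $j\notin J$, the integral over $\nu_j$ produces $w_j\check f$ from each function $f$ of $\nu_j$, and this is the distribution representing $f$. For $j\in J$ we are in case (R), and $t_j=-e^{y_j}\neq1$, so $\delta_1$ does not contribute. The splittings choose a pair $(\lambda_j,\mu_j)$ independently for each $j\in J$. If $T_j=\BC^\times$, every pair in the disc occurs, with the sign $\chi_{\lambda_j-\mu_j}(-1)$. If $T_j=\BR^\times$, exactly the pairs of real entries occur, with the sign $(-1)^{\mathsf a}$, because the two entries of a $\GL_2$-block cannot be separated. In both cases the sign times $e^{i\langle y_j,\lambda_j-\mu_j\rangle}$ is $\chi_{\lambda_j,\mu_j}(t_j)$. So the sum over the pairs, divided by $\Delta_j(t_j)$, is $\CW_j$. This proves the claim.

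We sum \eqref{equ: chart} over $\alpha$ and $J$. By \eqref{equ: partition}, the test functions add up to $1$ where $\log\|t\|\leqslant c\Lambda$. They are moderate and the $\CW_j$ decay exponentially, so we may replace their sum by $1$ with negligible error. Each $\CW_j$ has mass $0$, and $\CT_c$ has mass $\one(0)$. Therefore
\[
\CH_\sigma(\Op_h(a))=\one(0)\int_{H/S}\Big(\delta_{v_0^\natural}\otimes\bigotimes_j\Fm_j^\natural\Big)\big(v\mapsto a(x\cdot v)\big)\,dx+O(h^{1-2\delta}\Lambda^C).
\]
By \eqref{equ: one} and \eqref{equ: orbital}, the main term is $\iota(\pi,\sigma)\Orb(p^\natural,a)$.
\end{proof}

\section{Applications}\label{section: applications}

\subsection{The range of the formula}

\begin{proof}[Proof for Theorem \ref{thm: range}]
Point (1) follows from Lemma \ref{lem: stabilizer}(2).

For Point (2), the group $S$ is trivial at every point of $K$. So \eqref{equ: orbital} has no factors $\Fm_{r_j}$, and it is a smooth function of $p$ with first derivatives $O(h^{-\delta})$. We may therefore replace $p^\natural$ by $p_h$ in Theorem \ref{thm: main}. Finitely many neighborhoods $\CN$ cover a bounded set.

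For Point (3), take $h=1/T$ and $p^0=(z(z^2-1),z^2)$. Point (1) applies, and the only resonance is $m=0$. An adapted point satisfies $p^\natural=p^0+O(1/T)$ and
\[
|R_0(p^\natural)|=(2\pi/T)^2\exp\Big(2\Re\frac{L'}{L}\big(\tfrac12,\sigma\big)\Big).
\]
We use \eqref{equ: orbital}, Lemma \ref{lem: etale}, and Lemma \ref{lem: log} with $r'\to0$. They show that $\Orb(p^\natural,a)$ is an affine function of $\log|R_0(p^\natural)|$, with coefficients depending only on $a$, up to $O(T^{-1}\log T)$.
\end{proof}

\begin{rmk}\label{rmk: outside}
Let $\mathrm{Res}$ be the resultant of $P$ and $Q$. For $a$ supported in $\CU$, \eqref{equ: orbital} bounds $\Orb(\cdot,a)$ by a power of $\log(2+|\mathrm{Res}|^{-1})$. This fails near a point $\xi_0$ commuting with a nonzero nilpotent $Y\in\Fh$. Indeed, let $a\geqslant0$ with $a(\xi_0)>0$, let $\xi_1$ be stable, and put $\xi=\xi_0+\tau\xi_1$ with $\tau\to0^+$. Then $|\mathrm{Res}(\xi)|\gg\tau^C$, and $e^{uY}\cdot\xi$ stays near $\xi_0$ for $|u|\leqslant\tau^{-c}$. Hence $\Orb(\Pi(\xi),a)\gg\tau^{-c}$.
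\end{rmk}

\subsection{Averages of branching coefficients}

\begin{proof}[Proof for Theorem \ref{thm: average}]
We may assume that $T$ is large, and we put $h=1/T$. We use the composition formula of \cite{NV21}, which comes from the Taylor expansion of the Campbell-Hausdorff series. For fixed $a,a'\in C_c^\infty(\Fg)$ it reads
\[
\Op_h(a')\Op_h(a)=\sum_{k<N}h^k\Op_h(a'\star_ka)+\pi(f_N),\qquad\|f_N\|_{C^{N_0}}\ll h^{N-C}.
\]
Here $\star_0$ is the product, and for $k\geqslant1$ the operator $\star_k$ is bidifferential and differentiates both arguments.

In cases (R), (C), the matrices in companion form give a section of $\Pi$ inside the open set where $b$ is cyclic, on which $H$ acts freely. Choose a real symbol $a$ supported in this open set and equal to $1$ near the part of the section where all roots have modulus at most $1$. Put $A=\Op_h(a)$, which is self-adjoint and has norm $O(1)$. By Theorem \ref{thm: range}(2) and (F3),
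\[
\CH_\sigma(A^2)=\Orb(p_h,a^2)+o(1)\gg1
\]
for all $\pi,\sigma$ in the theorem. Let $v$ run over an orthonormal basis of $\pi$. Bessel's inequality gives
\[
\sum_\sigma\CL(\pi,\sigma)\ll\sum_\sigma\CL(\pi,\sigma)\CH_\sigma(A^2)\leqslant\int_{\Gamma_H\backslash H}\sum_v|Av(x)|^2\,dx .
\]

We bound the integrand by averaging, as in \cite{BR02}. Any two points of $\Gamma\backslash G$ are related by $x=yg$, with $g$ in a fixed compact set. Choose a real symbol $a'$ equal to $1$ near $g\cdot\operatorname{supp}a$ for all such $g$, and put $A'=\Op_h(a')$. The composition formula gives $\pi(g)A=A'\pi(g)A+\pi(f)$, where $f$ is bounded and has fixed compact support. Hence, for every $y$,
\[
\sum_v|Av(x)|^2=\sum_v|\pi(g)Av(y)|^2\ll1+\sum_v|A'v(y)|^2 .
\]
Integrating over $y$ gives the bound $O(1+\tr A'^2)$. By (F1) and (F2), $\tr A'^2\ll h^{-d'}$, where $d'$ is the degree of $|D_\Fg|^{1/2}$. This degree is the real dimension of a maximal unipotent subgroup of $G$, which equals $d$.
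\end{proof}

\appendix
\section{A conjugation lemma}

For $X\in\Fg$, we write $X_\eps$ for its component in $\Fg_\eps$.

\begin{lem}\label{lem: conjugation}
Let $\eps e^{Y_0}$ have $\alpha$-margin at least $3\vartheta/2$, and let $|\eps|+|Y_0|\ll\Lambda$. For $Y\in\Fg_\eps$ and $X\in\Fg$ with $|Y-Y_0|,|X|\leqslant\Lambda^{-C'}$, there is $U(Y,X)\in\Fg_\eps$ such that $\eps e^Ye^X$ is $G$-conjugate to $\eps e^{U(Y,X)}$. The map $U$ is analytic and moderate, and
\[
U(Y,X)=Y+X_\eps+O(\Lambda^C|X|^2).
\]
\end{lem}
\begin{proof}
For $U\in\Fg_\eps$ near $Y_0$, define an operator $\rho_U$ on $\Fg$ by substituting $z=\ad U$ in
\[
\frac1{1-e^{-z}}-\frac1z\ \text{ on }\Fg_\eps,\qquad\frac1{1+e^{-z}}\ \text{ on }\Fg_\eps^\perp .
\]
The eigenvalues of $\ad Y_0$ satisfy $|\Im z|\leqslant2\pi-2\vartheta$ on $\Fg_\eps$, and $|\Im z|\leqslant\pi-2\vartheta$ on $\Fg_\eps^\perp$. The two functions are holomorphic and bounded on slightly larger strips. By (M), $\rho_U$ is holomorphic and $O(\Lambda^C)$ on a ball of radius $\Lambda^{-C}$ around $Y_0$ in the complexification of $\Fg_\eps$. Consider the system
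\[
\dot U=A_\eps,\qquad\dot A=[\rho_UA,A],\qquad U(0)=Y,\quad A(0)=X .
\]
For large $C'$ it has a solution on $[0,1]$, which is holomorphic in $(Y,X)$ and satisfies $A=X+O(\Lambda^C|X|^2)$. Put $U(Y,X)=U(1)$. It has the stated expansion, and it is moderate by Cauchy's estimates.

For real $Y,X$, define $k(t)\in G$ by $k^{-1}\dot k=-\rho_UA$ and $k(0)=1$. Then $k\cdot A=X$ for all $t$. The path $g=k\eps e^Uk^{-1}$ satisfies
\[
k^{-1}\cdot(g^{-1}\dot g)=\big(1-\Ad(\eps e^U)^{-1}\big)\rho_UA+\frac{1-e^{-\ad U}}{\ad U}A_\eps=A,
\]
as one checks separately on $\Fg_\eps$ and on $\Fg_\eps^\perp$. So $g^{-1}\dot g=X$, and $g(1)=\eps e^Ye^X$.
\end{proof}

\begin{thebibliography}{BPCZ22}

\bibitem[AM00]{AM00} A.~Alekseev and E.~Meinrenken. The non-commutative Weil algebra. \emph{Invent. Math.}, 139:135--172, 2000.

\bibitem[BP20]{BP20} R.~Beuzart-Plessis. A local trace formula for the Gan-Gross-Prasad conjecture for unitary groups: the Archimedean case. \emph{Ast\'erisque}, 418, 2020.

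\bibitem[BPCZ22]{BPCZ22} R.~Beuzart-Plessis, P.-H.~Chaudouard, and M.~Zydor. The global Gan-Gross-Prasad conjecture for unitary groups: the endoscopic case. \emph{Publ. Math. IH\'ES}, 135:183--336, 2022.

\bibitem[BR02]{BR02} J.~Bernstein and A.~Reznikov. Sobolev norms of automorphic functionals. \emph{Int. Math. Res. Not.}, 2002(40):2155--2174, 2002.

\bibitem[Bur99]{Bur99} J.-F.~Burnol. The explicit formula and the conductor operator. arXiv:math/9902080, 1999.

\bibitem[CCZ26]{CCZ26} C.~Chen, R.~Chen, and J.~Zou. Fourier-Jacobi models for real symplectic-metaplectic groups: the basic case. arXiv:2601.09062, 2026.

\bibitem[Che23]{Che23} C.~Chen. Multiplicity formula for induced representations: Bessel and Fourier-Jacobi models over Archimedean local fields. arXiv preprint, August 2023.

\bibitem[CHH88]{CHH88} M.~Cowling, U.~Haagerup, and R.~Howe. Almost $L^2$ matrix coefficients. \emph{J. Reine Angew. Math.}, 387:97--110, 1988.

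\bibitem[Con99]{Con99} A.~Connes. Trace formula in noncommutative geometry and the zeros of the Riemann zeta function. \emph{Selecta Math.}, 5:29--106, 1999.

\bibitem[CP94]{CP94} Y.~Colin de Verdi\`ere and B.~Parisse. \'Equilibre instable en r\'egime semi-classique I: concentration microlocale. \emph{Comm. Partial Differential Equations}, 19:1535--1563, 1994.

\bibitem[DHV84]{DHV84} M.~Duflo, G.~Heckman, and M.~Vergne. Projection d'orbites, formule de Kirillov et formule de Blattner. \emph{M\'em. Soc. Math. France}, 15:65--128, 1984.

\bibitem[GGP12]{GGP12} W.~T.~Gan, B.~H.~Gross, and D.~Prasad. Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups. \emph{Ast\'erisque}, 346:1--109, 2012.

\bibitem[Ham26]{Ham26} T.~Hammonds. Relative character asymptotics beyond stability for $\mathrm{PGL}_2\times\mathrm{GL}_1$. arXiv:2602.14845, 2026.

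\bibitem[HC66]{HC66} Harish-Chandra. Discrete series for semisimple Lie groups II. \emph{Acta Math.}, 116:1--111, 1966.

\bibitem[He17]{He17} H.~He. On the Gan-Gross-Prasad conjecture for $U(p,q)$. \emph{Invent. Math.}, 209:837--884, 2017.

\bibitem[II10]{II10} A.~Ichino and T.~Ikeda. On the periods of automorphic forms on special orthogonal groups and the Gross-Prasad conjecture. \emph{Geom. Funct. Anal.}, 19:1378--1425, 2010.

\bibitem[KV78]{KV78} M.~Kashiwara and M.~Vergne. The Campbell-Hausdorff formula and invariant hyperfunctions. \emph{Invent. Math.}, 47:249--272, 1978.

\bibitem[KZ82]{KZ82} A.~W.~Knapp and G.~J.~Zuckerman. Classification of irreducible tempered representations of semisimple groups. \emph{Ann. of Math.}, 116:389--455, 1982.

\bibitem[Nel23]{Nel23} P.~D.~Nelson. Spectral aspect subconvex bounds for $\mathrm U_{n+1}\times\mathrm U_n$. \emph{Invent. Math.}, 232:1273--1438, 2023.

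\bibitem[NV21]{NV21} P.~D.~Nelson and A.~Venkatesh. The orbit method and analysis of automorphic forms. \emph{Acta Math.}, 226:1--209, 2021.

\bibitem[Ros78]{Ros78} W.~Rossmann. Kirillov's character formula for reductive Lie groups. \emph{Invent. Math.}, 48:207--220, 1978.

\bibitem[Ros80]{Ros80} W.~Rossmann. Limit characters of reductive Lie groups. \emph{Invent. Math.}, 61:53--66, 1980.

\bibitem[SZ12]{SZ12} B.~Sun and C.-B.~Zhu. Multiplicity one theorems: the Archimedean case. \emph{Ann. of Math.}, 175:23--44, 2012.

\bibitem[Xue23]{Xue23} H.~Xue. Bessel models for real unitary groups: the tempered case. \emph{Duke Math. J.}, 172:995--1031, 2023.

\end{thebibliography}
\end{document}
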